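\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The zeroth law at all small viscosities]{The zeroth law at all small viscosities for freely decaying Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zeroth law of turbulence asserts that the energy lost by a viscous fluid does not tend to zero with the viscosity. We prove it, in its statistical form and for all small viscosities, for the unforced Navier--Stokes equations on $\TT^3$. We construct a homogeneous ensemble of finite energy data, independent of the viscosity, that loses any prescribed fraction less than one of its energy in unit time, with probability tending to one as $\nu\to0$. The Littlewood--Paley energy flux is nearly constant through an inertial range. Each single datum dissipates for all viscosities outside a sparse set, and in dimension five a single datum dissipates for all small viscosities. The dissipation is produced by bands of fast vortex dipoles that carry almost no energy.
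\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid on which no force acts obeys the equations
\begin{equation}\label{NS}
\p_tu+(u\cdot\n)u=-\n p+\nu\Delta u,\qquad \n\cdot u=0 .
\end{equation}
We take $x\in\TT^3=(\RR/2\pi\ZZ)^3$. Up to time $1$, a regular solution loses the amount $2\nu\int_0^1\|\n u\|_2^2\,dt$ of its energy $\|u\|_2^2$. The theories of Kolmogorov \cite{K} and Onsager \cite{O} rest on the hypothesis that this loss stays bounded away from zero as $\nu\to0$. This is the zeroth law of turbulence (see Frisch \cite{F}). It concerns averages over an ensemble of states chosen without reference to $\nu$, and it concerns all large Reynolds numbers. Bru\`e and De Lellis \cite{BD} give a deterministic formulation, in which the data are allowed to vary in a compact subset of $L^2$.

Much is known about the inviscid side of the question. Weak solutions of the Euler equations with more than $1/3$ of a derivative conserve energy \cite{CET}. Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS} extended this to the critical space $B^{1/3}_{3,c(\mathbb N)}$, and Isett \cite{I} showed that conservation fails below $1/3$. The paper \cite{CCFS} also exhibits a vector field whose energy flux does not vanish. Its authors point out that this field is not a solution, and that no lower bounds were known for slightly viscous flows.

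The lower bounds obtained since then, as far as we know, all use an external agent. For passive scalars the drift is prescribed \cite{DEIJ,CCS,AV,EL,HR}. It can be a weak solution of the Euler equations \cite{BSW}, but it is not itself subject to viscosity. Following Jeong and Yoneda \cite{JY}, Bru\`e and De Lellis \cite{BD} made such a scalar the third component of a solution of \eqref{NS} with a force. The force depends on $\nu$ and sustains the drift. This approach was developed in \cite{BCCDS,Ch,JS,CP,Li}, and a flow driven through the boundary is treated in \cite{Bd}.

In this paper we prove the zeroth law with no force and no boundary. For any $\delta>0$ we construct a translation invariant ensemble of data, independent of $\nu$, for which
\[
\liminf_{\nu\to0}\ \Big\langle 2\nu\int_0^1\|\n u\|_2^2\,dt\Big\rangle\ \ge\ (1-\delta)\,\big\langle\|u_0\|_2^2\big\rangle
\]
(Theorem \ref{main}). The limit is taken over all values of $\nu$, not along a sequence. We also obtain the deterministic formulation of \cite{BD} with zero force, again for all small $\nu$, and dissipation for each fixed datum outside a sparse set of viscosities (Theorem \ref{single}). The energy flux of \cite{CCFS} is nearly constant through an inertial range (Corollary \ref{flux}). In the inviscid limit we obtain Euler flows that lose energy (Section \ref{s:limit}).

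As in \cite{JY,BD}, our flows do not depend on $x_3$, so that $u_3$ is a passive scalar. The difficulty is that the planar flow, including the fine structures that are needed last, must be present at time zero and survive on its own. We make it from vortex dipoles that circle the torus in horizontal lanes at very high speed. They move so fast that they feel only averages of the surrounding flow, and the lanes keep their order. The lanes are grouped in bands, which drift upward through the fluid one after another. Each band shears the fluid strongly, and a weak strain tilts it before the next band arrives. In Section \ref{s:vortices} we control the vortices in the presence of viscosity, and in Section \ref{s:mixing} we prove that they mix.

Several ingredients have earlier sources. Mixing by successive shears is used in \cite{DEIJ,EL}, and the shear left behind by a moving body is the drift of Darwin \cite{Da}. Fast dipoles appear, within convex integration, in \cite{BCK}. Our confinement of vortex cores adapts to viscous flow the energy argument and the modified distance of Meyer \cite{M}, which build on \cite{MP,ISG}. A single viscous dipole is analyzed in \cite{DG}. For the use of stochastic trajectories in this subject see \cite{DE}.

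We note what is not proved. Our data are unbounded and belong to $H^s$ only for small $s>0$, and we obtain no uniform bounds near the Onsager exponent. We do not show that the dissipation converges, only that it is eventually within $\delta$ of its largest possible value. In three dimensions we cannot remove the exceptional viscosities for a single datum. These are the viscosities at which one generation of dipoles decays at high Reynolds number. In dimension five they can be removed (Corollary \ref{five}).

\section{Preliminaries}

We write $a\les b$ or $a=O(b)$ for inequalities with absolute constants, and we identify $\RR^2$ with $\mathbb C$. Let $G$ be the Green function of $\Delta$ on $\TT^2$, let $G_0=\frac1{2\pi}\log|x|$, and put $K=\n^\perp G$, $K_0=\n^\perp G_0$, where $\n^\perp=(-\p_2,\p_1)$. The difference $G-G_0$ is smooth and even near $0$.

A field $u=(v,\theta)$ that is independent of $x_3$ and has zero mean solves \eqref{NS} when
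\begin{equation}\label{sys}
\p_t\omega+v\cdot\n\omega=\nu\Delta\omega,\quad v=K*\omega,\qquad
\p_t\theta+v\cdot\n\theta=\nu\Delta\theta .
\end{equation}
For $v(0)\in L^2$ and smooth $\theta(0)$ this system has a unique solution, which is smooth for $t>0$ and satisfies the energy equality. We always mean this solution. (By the argument of \cite{BLNNT} there is no other Leray--Hopf solution.) The fraction of energy dissipated is
\[
\cD_\nu(u_0)=\frac{2\nu}{\|u_0\|_2^2}\int_0^1\|\n u\|_2^2\,dt=1-\frac{\|u(1)\|_2^2}{\|u_0\|_2^2}.
\]
We use two standard estimates. If $\|v(0)\|_2\le1$ and $0<\nu,t\le1$, then
\begin{equation}\label{smooth}
\|v(t)\|_{H^8}\les(\nu t)^{-C}.
\end{equation}
If $Y,Y'$ are area preserving maps with $|Y-Y'|\le d$ on the support of $\omega$, then
\begin{equation}\label{holder}
\|K*(\omega\circ Y^{-1}-\omega\circ Y'^{-1})\|_\infty\les\|\omega\|_\infty d^{1/2}.
\end{equation}

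Let $\beta$ be a planar Brownian motion multiplied by $\sqrt{2\nu}$. Put $v^\beta(x,t)=v(x+\beta(t),t)$ and let $Y_t$ be the flow of $v^\beta$. Every solution of $\p_tf+v\cdot\n f=\nu\Delta f$ is given by
\begin{equation}\label{rep}
f(t)=\EE\big[f(0)\circ(Y_t+\beta(t))^{-1}\big].
\end{equation}
We call $\beta$ \emph{tame} if $|\beta|\le\nu^{1/3}$ on $[0,1]$. This fails with probability $O(\nu^{10})$.

\begin{lemma}\label{riesz}
Let $f\le(\pi\rho^2)^{-1}$ be a probability density on $\RR^2$ with finite second moment, and let $f_*$ be the uniform density on a disc of radius $\rho$. Then
\[
\iint_{|y-y'|\ge6\rho}f(y)f(y')\le D[f]:=\iint\log|y-y'|\,\big(f(y)f(y')-f_*(y)f_*(y')\big).
\]
\end{lemma}

\begin{proof}
Write $\log(s/2\rho)=\log_+(s/2\rho)-\log_+(2\rho/s)$. By the Riesz rearrangement inequality and the bathtub principle \cite{LL}, the double integral of the last kernel is largest for $f_*$. The kernel $\log_+(s/2\rho)$ vanishes on the support of $f_*\otimes f_*$ and exceeds $1$ for $s\ge6\rho$.
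\end{proof}

Two point vortices of circulations $\pm4\pi$ at $\pm i$ travel to the right with speed $1$. In their frame a fluid particle obeys
\begin{equation}\label{pair}
\frac{d\zeta}{d\tau}=-\overline{\Phi'(\zeta)},\qquad
\Phi(\zeta)=\zeta+2i\log\frac{\zeta-i}{\zeta+i},\qquad \Phi'=1-\frac4{\zeta^2+1}.
\end{equation}
The vortices carry with them the interior of the oval $|\zeta|^2+1=2\zeta_2\coth(\zeta_2/2)$, which passes through the stagnation points $\pm\sqrt3$. Outside the oval, $|\zeta|\ge1$ and $|\zeta\mp i|\ge1$. Let $E$ be the matrix with $Ee_1=0$, $Ee_2=e_1$.

\begin{lemma}\label{drift}
Along the trajectory of \eqref{pair} outside the oval on which $\Im\Phi=b\ne0$,
\begin{equation}\label{time}
\int_\RR|\zeta|^{-2}d\tau\les\frac{\log(2+1/|b|)}{1+|b|}.
\end{equation}
The propagator of the linearized equation from $\tau=-\infty$ to $\tau=\infty$ is $I+g'(b)E$. Here $g$ is even, and
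\[
|g'(b)|\les\frac1{|b|(1+|b|)},\qquad 0<g''(b)\les b^{-2},\qquad g''(b)\gtrsim b^{-2}\ \text{ for }|b|\le1 .
\]
\end{lemma}

\begin{proof}
By symmetry let $b>0$. On the part of the upper half plane outside the oval, $\Im\Phi$ is positive and vanishes on the boundary, and $\Phi=\zeta+O(1/\zeta)$. So $\Phi$ maps this domain conformally onto the upper half plane. Its inverse $\Psi$ has square root singularities at the images of $\pm\sqrt3$, and $\Psi'-1$ decays quadratically. Along a trajectory $\Phi=\phi+ib$ with $d\tau=-|\Psi'|^2d\phi$, which gives \eqref{time}. The limits of $\zeta+\tau$ as $\tau\to\pm\infty$ exist, together with their derivatives with respect to the initial point. Both have imaginary part $b$, and they differ by
\[
g(b)=\int_\RR\big(|\Psi'(\phi+ib)|^2-1\big)\,d\phi .
\]
This identifies the propagator. Finally $g''=\int\Delta|\Psi'|^2d\phi=4\int|\Psi''|^2d\phi$. The bounds follow because $|\Psi''|$ is comparable to the $-3/2$ power of the distance near the two singular points, and decays cubically.
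\end{proof}

\section{Energy dissipation and energy flux}

\subsection{Construction of the initial data}

The construction depends on a small absolute constant $\e$, on a large integer $m_0$ chosen after $\e$, and on numbers $\alpha_m\in[m^2,m^2+m]$, $m\ge m_0$. Put
\[
N_m=\lceil\exp\exp\alpha_m\rceil,\qquad k_m=\lceil\exp(2m^2)\rceil,\qquad k_*=k_{m_0}.
\]
There is one \emph{band} for each $k\ge k_*$. It belongs to \emph{generation} $m$ if $k_m\le k<k_{m+1}$. For such $k$,
\begin{equation}\label{par}
\log N_m\le k\le(\log N_m)^3,\quad N_{m+1}\ge N_m^m,\quad k_{m+1}-k_m\ge m\log N_{m+1}.
\end{equation}
With band $k$ we associate
\[
N=N_m,\qquad n=k^{24},\qquad h=N^{-5},\qquad r=N^{-1000},\qquad \rho=r^{100}.
\]
We attach an index to these letters when needed. Any fixed power of $n$ is $N^{o(1)}$.

Band $k$ consists of $N$ dipoles, $j=1,\dots,N$, with parameters
\[
\Gamma_j=\frac nN\Big(1+\frac j{N^2}\Big),\quad V_j=\frac{\Gamma_j}{4\pi r},\quad
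c_j=i\Big(\frac1k-\frac j{N^6}\Big),\quad d_j=\frac{2irV_j}{V_j-i}.
\]
Dipole $j$ has two vortices $\pm\Gamma_jf_0(\cdot-z_j^\pm)$ centered at $z_j^\pm=c_j\pm d_j/2$. Here $f_0$ is the uniform probability density on $B(0,\rho)$, radially mollified at scale $\rho^3$. The self-induced velocity of the pair is $V_j+i$. For distinct dipoles of one generation,
\begin{equation}\label{speeds}
r^{-0.99}\le V_j\le r^{-1},\qquad |V_i-V_j|\ge r^{-0.99}.
\end{equation}

We add a background vorticity $\omega^B=\e\varphi(x_2)\cos x_1$, where $\varphi\ge0$ is a fixed nonzero smooth function supported in $(5/2,3)$. Its stream function is $\cos x_1$ times a negative function of $x_2$. Hence its velocity $U^B$ satisfies
\begin{equation}\label{tilt}
\p_1U^B_2\gtrsim\e\qquad\text{for }|x_1|\le1 .
\end{equation}

Let $\omega_0^{(m)}$ be the sum of $\omega^B$ and the generations up to $m$, with $\omega_0^{(m_0-1)}=\omega^B$, and let $v_0^{(m)}=K*\omega_0^{(m)}$. One dipole has energy $O(\Gamma^2\log N)$. Two dipoles of one generation have interaction energy $O(\Gamma^2r^2N^{12})$. Therefore
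\begin{equation}\label{small}
\|v_0^{(m)}-v_0^{(m-1)}\|_2\le N_m^{-1/3}.
\end{equation}
Also $\|v_0^{(m)}\|_{H^8}\le N_m^C$. By interpolation $v_0=\lim v_0^{(m)}$ exists in $H^{s_0}$ for an absolute $s_0>0$. It is smooth away from the line $x_2=0$, and $\|v_0\|_2\le1/2$.

Finally let $\theta_0=\phi(x)\cos\kappa x_2$. Here $\phi$ is a fixed nonzero smooth function, odd in $x_1$, with $|\phi|\le1$ and support in
\[
\mathcal T=[-\tfrac12,\tfrac12]\times[\tfrac14,\tfrac12],
\]
and $\kappa$ is the largest value that $r_{m_0}^{-3}$ can take. Then $\|\theta_0\|_2\gtrsim1$. Our datum is
\begin{equation}\label{datum}
u_0=(v_0,\Theta\theta_0),\qquad \Theta\text{ a large constant}.
\end{equation}

\subsection{Dissipation}

\begin{prop}\label{key}
There are absolute constants $B$ and $A\ge4B$ such that the following holds when $m_0$ is large. Let $m>m_0$ and $N_{m+1}^{-A}\le\nu\le N_m^{-A}$. If a solution of \eqref{sys} has $\|v(0)-v_0^{(m)}\|_2\le\nu^B$ and $\theta(0)=\theta_0$, then $\|\theta(1)\|_2\les k_*^{-2}$.
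\end{prop}

The proof occupies Sections \ref{s:vortices} and \ref{s:mixing}. We first draw the consequences.

\begin{thm}\label{main}
For every $\delta\in(0,1)$ there is a translation invariant probability measure $\mu$, carried by a bounded set of nonzero divergence-free fields in $H^{s_0}(\TT^3)$, such that for all sufficiently small $\nu$
\[
\mu\{u_0:\ \cD_\nu(u_0)<1-\delta\}\les(\log\log1/\nu)^{-1/2}.
\]
In particular
\[
\liminf_{\nu\to0}\int\Big(2\nu\int_0^1\|\n u\|_2^2\,dt\Big)d\mu\ge(1-\delta)\int\|u_0\|_2^2\,d\mu .
\]
\end{thm}

\begin{thm}\label{single}
Given $\delta\in(0,1)$, take $m_0$ and $\Theta$ large. Then, for every choice of $(\alpha_m)$, the datum \eqref{datum} has the following properties.
\begin{enumerate}
\item[(i)] $\cD_\nu(u_0)\ge1-\delta$ for all small $\nu$ outside a set that has density zero in the variable $\log\log1/\nu$.
\item[(ii)] There are smooth data $u_0^\nu\to u_0$ in $H^{s_0}$ with $\cD_\nu(u_0^\nu)\ge1-\delta$ for all small $\nu$.
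\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{single}]
The equation for $\theta$ is linear, and $\|v(t)\|_2\le1$. So whenever Proposition \ref{key} applies, $1-\cD_\nu\les\Theta^{-2}+k_*^{-4}$, and we choose $\Theta$ and $m_0$ to make $1-\cD_\nu\le\delta$. For (ii) take $u_0^\nu=(v_0^{(m)},\Theta\theta_0)$ when $N_{m+1}^{-A}<\nu\le N_m^{-A}$.

By \eqref{small}, $\|v_0-v_0^{(m)}\|_2\le2N_{m+1}^{-1/3}$. This is at most $\nu^B$ when $\nu\ge N_{m+1}^{-1/A}$. Hence the proposition applies to $u_0$ itself for every small $\nu$, unless
\begin{equation}\label{except}
|\log\log(1/\nu)-\alpha_m|\le1+\log A\qquad\text{for some }m .
\end{equation}
These intervals have a fixed length and $\alpha_m\ge m^2$, which proves (i).

Now choose the $\alpha_m$ independently and uniformly in $[m^2,m^2+m]$, and translate $u_0$ by an independent uniform element of $\TT^3$. Let $\mu$ be the resulting law. For a given small $\nu$, \eqref{except} is possible for at most two values of $m$. They are comparable to $(\log\log1/\nu)^{1/2}$, and for each of them the probability is $O(1/m)$.
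\end{proof}

\begin{cor}\label{five}
On $\TT^5$ there is one datum in $L^2$ with a family of solutions of \eqref{NS}, smooth for $t>0$, such that $\liminf_{\nu\to0}\cD_\nu\ge1/3$.
\end{cor}

\begin{proof}
Let $(v,\theta)(x_1,x_2,t)$ and $(v',\theta')(x_3,x_4,t)$ be the solutions built with $\alpha_m=m^2$ and with $\alpha_m=m^2+m$. Then $(v,v',\Theta(\theta+\theta'))$ solves \eqref{NS}. The functions $\theta$ and $\theta'$ are orthogonal and have equal initial norms. No small $\nu$ satisfies \eqref{except} for both sequences.
\end{proof}

\subsection{Energy flux}

Let $\lambda_Q=2^Q$, and let $S_Q$ be the Littlewood--Paley truncation of \cite{CCFS}. Its symbol lies between $0$ and $1$, equals $1$ for $|\xi|\le\lambda_Q$, and vanishes for $|\xi|\ge2\lambda_Q$. The flux is
\[
\Pi_Q=\int\operatorname{Tr}[S_Q(u\otimes u)\cdot\n S_Qu]\,dx .
\]
It is negative when energy leaves the low frequencies.

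\begin{cor}\label{flux}
There is $Q_0$, independent of $\nu$, such that with $\mu$-probability tending to $1$ as $\nu\to0$,
\[
(1-3\delta)\|u_0\|_2^2\le-2\int_0^1\Pi_Q\,dt\le\|u_0\|_2^2
\quad\text{for all }\ \lambda_{Q_0}\le\lambda_Q\le(\delta/8\nu)^{1/2}.
\]
\end{cor}

\begin{proof}
We have
\[
-2\int_0^1\Pi_Q\,dt=\|S_Qu_0\|_2^2-\|S_Qu(1)\|_2^2-2\nu\int_0^1\|\n S_Qu\|_2^2\,dt .
\]
The first term is at least $(1-\delta)\|u_0\|_2^2$ for $Q\ge Q_0$, by the bound in $H^{s_0}$. The other two are each at most $\delta\|u_0\|_2^2$ in size when $\cD_\nu\ge1-\delta$.
\end{proof}

\section{Motion of the vortices}\label{s:vortices}

From now on $m$, $\nu$ and the solution are as in Proposition \ref{key}. Only generations $l\le m$ are considered.

\subsection{Preparations}

Let $v'$ be the solution with datum $v_0^{(m)}$. If $A$ is large, then $\|v_0^{(m)}\|_{H^8}\le\nu^{-1}$. The usual $H^8$ estimate gives $\|v'\|_{H^8}\le2\nu^{-1}$ up to time $\nu^{10}$, and so $\|v'(\nu^{10})-v_0^{(m)}\|_{H^4}\les\nu^8$. On this time interval $\|v-v'\|_2\le2\nu^B$. Interpolating with \eqref{smooth}, we get $\|(v-v')(\nu^{10})\|_{H^4}\le\nu^4$ if $B$ is large. The scalar changes in $L^2$ by $O(\kappa^2\nu^{10})\le\nu$ during this time, and its later evolution is a contraction. We may therefore move the origin of time to $\nu^{10}$ and assume
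\begin{equation}\label{restart}
\|\omega(0)-\omega_0^{(m)}\|_{C^1}\le\nu^3,\qquad\theta(0)=\theta_0 .
\end{equation}
It suffices to bound $\|\theta(7/8)\|_2$. The energy inequality, the maximum principle and Duhamel's formula give
\[
\|v\|_2\le1,\qquad\|\omega\|_\infty+\|v\|_\infty\le N_m^C,\qquad\|\n\omega\|_\infty\le\nu^{-1}N_m^C .
\]
We call a quantity \emph{negligible} if it is $O(\nu^cN_m^C)$ with absolute $c,C>0$. Only finitely many such exponents occur, and we take $A$ so large that all negligible quantities are at most $r_m^{1000}$.

For each vortex let $f(t)$ be the probability density on $\RR^2$ that solves $\p_tf+v\cdot\n f=\nu\Delta f$ with its initial profile. Let $z(t)$ be the center of mass of $f$. Then $f\le(\pi\rho^2)^{-1}$ and $\dot z=\int vf$. For dipole $j$ put
\[
c_j=\frac{z_j^++z_j^-}2,\quad d_j=z_j^+-z_j^-,\quad w_j=\frac{\Gamma_j}{2\pi i\,\overline{d_j}},\quad y_j=\Im c_j .
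\]
The horizontal line at height $y_j$ is its \emph{lane}.

\begin{prop}\label{motion}
For $0\le t\le1$ the following hold.
\begin{enumerate}
\item[(a)] For tame $\beta$, $Y_t$ maps the initial support of each vortex into $B(z(t),r^{10})$, and the support of $\omega^B$ into $\{2\le x_2\le4\}$.
\item[(b)] $|w_j-V_j-i|\le1/10$ and $|y_j-t|\le1/10$.
\item[(c)] The signed distance between any two adjacent lanes is between half and twice its initial value.
\end{enumerate}
Moreover $\dot c_j=V_j+i+O(\e)$ and $|\dot d_j|\les r$. For two lanes of one band, $|\dot y_i(t)-\dot y_j(t')|\les h+|t-t'|$.
\end{prop}

We assume (a)--(c) on some initial time interval and improve them there. The proposition then follows by continuity. Note that (b) gives $d_j=2ir(1+O(1/V_j))$.

By (a) and \eqref{rep}, the vorticity is the contribution of the tame paths plus $O(\nu^3)$ in $L^\infty$. The part of $f$ outside $B(z,2r^{10})$ is negligible in $L^\infty$, in $L^1$ and in second moment. For $m_0\le l\le m+1$ put
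\begin{equation}\label{Ul}
U_l(x,t)=\EE\Big[1_{\rm tame}\int K(x-Y_t(a))\,\omega_0^{(l-1)}(a)\,da\Big].
\end{equation}
This is the field of the background and of the generations before $l$. Away from their vorticity, $\overline{U_l}$ is holomorphic. We record three facts.

\smallskip
(F1) For tame $\beta$, the difference $v^\beta-U_{m+1}$ is negligible in $L^\infty$. It is negligible in $C^1$ at points with $|x_2|\le3/2$ whose distance from each vortex is at least its $r/10$. The first claim follows from \eqref{holder}. Near the points in the second claim $|\omega|\les\nu^3$ and $|\n\omega|\le\nu^{-1}N_m^C$, so $\omega$ is negligible in $C^{1/2}$.

(F2) The contribution of dipole $j$ to \eqref{Ul} has $q$-th derivatives $O(\Gamma_jr|x-c_j|^{-2-q})$ for $|x-c_j|\ge4r$. Hence any set of dipoles of generation $l$ contributes $O(r_l^{0.9})$ in $C^4$ at distance at least $N_l^{-6}/4$ from them. For the next generation, $r_{l+1}^{0.9}\le r_l^{1000}$.

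(F3) By (F1) and (F2) the background vorticity moves with speed $O(\e)$. This improves the second part of (a), and gives $U_{m_0}=U^B+O(\e^2)$ in $C^4$ on $|x_2|\le3/2$.

\subsection{The cores}

Fix a vortex, with circulation $\Gamma$, $r\le|\Gamma|\le1$. Let $\chi$ be a cutoff equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$. For $|x-z|\le r/8$ put
\[
\psi(x,t)=\int\Big[G(x-x')-\chi\Big(\frac{x'-z}r\Big)G_0(x-x')\Big]\omega(x',t)\,dx' .
\]
In $B(z,r/2)$ the difference $\omega-\Gamma f$ is negligible. So for $|x-z|\le r/8$ we have $v=\Gamma K_0*f+\n^\perp\psi$ up to a negligible error. The kernel is smooth, and each derivative costs $r^{-1}$. We insert $\omega=\operatorname{curl}v$ and $\p_t\omega=\operatorname{curl}(\nu\Delta v-\operatorname{div}v\otimes v)$ and use only $\|v\|_2\le1$. Since $\int f\,K_0*f=0$, this gives
\[
|\n^q\psi|\les r^{-q-1}\ \ (1\le q\le3),\qquad|\dot z|\les r^{-2},\qquad|\p_t\n^2\psi|\les r^{-6}.
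\]

We pass to the variable $y=x-z$. Let $T(y,t)$ be $\Gamma^{-1}$ times the remainder in the first order Taylor expansion of $\psi$ at $z$, cut off at $|y|\sim r/8$. Then
\[
|T|+|\p_tT|+|y||\n T|+|y|^2|\n^2T|\les r^{-7}|y|^2 .
\]
Let $I(t)=\int|y|^2f$. For $|y|\le r/16$ the velocity in the moving frame is, up to a negligible error,
\begin{equation}\label{frame}
\Gamma\n^\perp(G_0*f+T)+e(t),\qquad|e|\les r^{-6}I .
\end{equation}

\emph{Energy.} Let $H=\int(\frac12G_0*f+T)f$. The first term of \eqref{frame} is orthogonal to $\n(G_0*f+T)$, and $\int f\,\n G_0*f=0$. The viscous term is negligible. Thus, up to negligible errors,
\[
\dot H=e\cdot\int f\n T+\int f\p_tT=O(r^{-7}I).
\]
Initially $D[f]\les\rho^2$. Hence $D[f(t)]\les\rho^2+r^{-7}\sup_{t'\le t}I(t')$. On the other hand $I=\frac12\iint|y-y'|^2ff$, so Lemma \ref{riesz} and (a) give $I\les\rho^2+r^{20}D[f]$. We conclude that
\begin{equation}\label{ID}
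I\les r^{200},\qquad D[f]\les r^{193}.
\end{equation}
Half of the mass lies within $O(\rho)$ of the origin. By Lemma \ref{riesz} again, the mass $M_0$ in $|y|\ge r^{20}/4$ is $O(r^{193})$.

\emph{Outer mass.} Put $\ell(y,t)=|y|e^{2\pi T}$. Then $\n\ell$ is orthogonal to $\n^\perp(G_0+T)$, and $|\p_t\log\ell|\les r^{-7}|y|^2$. The remaining part of the velocity \eqref{frame} is
\begin{equation}\label{rest}
\Gamma(K_0*f-K_0)+O(r^{190}).
\end{equation}
Let $\eta$ be a smooth function of $\ell/r^{20}$ that vanishes for $\ell\le r^{20}$ and equals $1$ for $\ell\ge2r^{20}$. Split $f=f_{\rm in}+f_{\rm out}$ at $|y|=r^{20}/4$. On the support of $\n\eta$ we have $|\p_t\eta|\les r^{33}$ and $|K_0*f_{\rm in}-K_0|\les r^{60}$. By the oddness of $K_0$,
\[
\Big|\int f_{\rm out}\,\n\eta\cdot K_0*f_{\rm out}\Big|\les\|\n^2\eta\|_\infty M_0^2\les r^{-40}M_0^2 .
\]
Therefore $\frac d{dt}\int\eta f\les r^{33}r^{193}$, and the mass in $|y|\ge3r^{20}$ is $O(r^{226})$.

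\emph{Confinement.} This outer mass induces a velocity $O((r^{226}\rho^{-2})^{1/2})=O(r^{13})$. So \eqref{rest} is $O(r^{13})$ in the annulus $r^{10}/8\le|y|\le r^{10}$. Along a tame trajectory in the annulus, $|\frac d{dt}\log\ell|\les r^3$. Such a trajectory cannot pass from $|y|=r^{10}/8$ to $|y|=r^{10}/2$ in unit time. This improves (a).

By \eqref{ID} and Taylor's formula, the contribution of dipole $j$ to \eqref{Ul} is
\begin{equation}\label{point}
u^j(x,t)=\Gamma_j\big(K(x-z_j^+)-K(x-z_j^-)\big)
\end{equation}
up to $O(r^{190})$ in $C^4$, at distance at least $r/10$ from $z_j^\pm$.

\subsection{The lanes}

Fix a generation $l$, and write $N=N_l$, $r=r_l$. We work at points with $|x_2|\le3/2$ that lie at least $N_{l-1}^{-6}$ below all earlier generations. There $\|U_l\|_{C^4}\les\e$. We claim that also
\begin{equation}\label{treg}
\begin{gathered}
|\p_tU_l|+|\n\p_tU_l|\le N^{1/100},\\
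|\p_tU_l(x,t)-\p_tU_l(x,t')|\le r^{0.4}\quad\text{if }|t-t'|\le r^{0.9}.
\end{gathered}
\end{equation}
To see this, differentiate \eqref{Ul} in time. On the support of $\omega_0^{(l-1)}$ we have $\dot Y_t=U_l(Y_t,t)+O(r^{0.9})$, by (F1) and (F2). By \eqref{holder}, $U_l$ is everywhere bounded and $\frac12$-H\"older in space and time, with norm at most $N_{l-1}^C$. The derivatives of the kernel are bounded by $N_{l-1}^C$ as well. Since $N_{l-1}^C=N^{o(1)}$, the claim follows. (For $l=m_0$ these bounds are constants.)

Fix a dipole $j$ of this generation and drop its index. Put $F=\overline{U_l}$ and $F_*=\sum\overline{u^i}$, where the sum is over the other dipoles of the generation. Both functions are holomorphic near $c$. A vortex does not move its own center of mass, and each of the two vortices gives the other the same velocity $-\Gamma K(d)=w+O(r)$. Therefore
\[
\dot c=w+\overline{F(c)}+O(r^{0.9}),\qquad\dot d=\overline{(F'+F_*')(c)\,d}+O(r^3).
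\]
In particular $|\dot d|\les r$. Since $d/\bar d=-w/\bar w$,
\[
\dot w=(F'+F_*')\frac{w^2}{\bar w}+O(r),\qquad\frac{w^2}{\bar w}=w+2i\Im w+O(1/V).
\]
The large term $F'w$ cancels in the equation for $P=w-F(c,t)$:
\begin{equation}\label{P}
\begin{gathered}
\dot P=F'\,(2i\Im P+F-2\bar F)-\p_tF+VF_*'+O(r^{0.9}),\\
\dot y=\Im P+O(r^{0.9}).
\end{gathered}
\end{equation}
Here $|VF_*'|\le N^{19}$, so $|\dot P|\les N^{19}$.

We now average, using the following elementary fact. Let $|\dot\xi-W|\les1$ with a constant $|W|\ge r^{-0.99}$. Let $\gamma(\xi,t)$ be $2\pi$-periodic in $\xi$ with mean $\langle\gamma\rangle(t)$. Suppose $|\gamma|\le b_1$, and $|\gamma(\xi,t)-\gamma(\xi,t')|\le b_2$ for $|t-t'|\le r^{0.9}$. Then
\[
\int_0^t\gamma(\xi(t'),t')\,dt'=\int_0^t\langle\gamma\rangle\,dt'+O(b_1r^{0.9}+b_2).
\]
For the proof, cut $[0,t]$ into intervals on which $\xi$ changes by $2\pi$. On each of them freeze $t'$ and integrate in $\xi$.

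The term of $VF_*'$ that comes from dipole $i$ is a function of $\xi=\Re(c-c_i)$, of $y-y_i$ and of $d_i$. It is a $\xi$-derivative, so its mean is zero. By \eqref{speeds} the fact applies. Since $|\dot y-\dot y_i|\les1$ and $|\dot d_i|\les r$, all these terms together contribute $O(N^{30}r^{0.9})$.

For the other terms of \eqref{P} we take $\xi=\Re c$. By \eqref{treg} and the bound on $\dot P$, we have $b_2\les r^{0.4}$. The means of $F'$ and $F'F$ vanish, and
\[
-2\langle F'\bar F\rangle=i\,\mathcal F_l(y,t),\qquad \mathcal F_l:=\p_2\langle|U_l|^2\rangle,\qquad|\mathcal F_l|+|\p_2\mathcal F_l|\les\e^2 .
\]
The mean $\langle F\rangle$ is real, independent of the height, and $O(\e)$. As $w(0)=V+i$, we obtain $w=V+i+O(\e)$ and
\begin{equation}\label{lane}
\dot y(t)=1+(U_l)_2\big((0,y(0)),0\big)+\int_0^t\mathcal F_l(y(t'),t')\,dt'+O(r_l^{0.4}).
\end{equation}
This improves (b), and gives the last assertions of the proposition.

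Consider two adjacent lanes, the upper one in generation $l$. Both satisfy \eqref{lane} with this $l$. Indeed, if the lower one is in generation $l+1$, then $U_{l+1}-U_l=O(r_l^{0.9})$ in $C^4$ on it. Their distance $\Delta$ thus obeys $|\dot\Delta|\les\e\Delta(0)+r_l^{0.4}$. Since $\Delta(0)\ge N_l^{-6}=r_l^{0.006}$, we get $\Delta=(1+O(\e))\Delta(0)$. This improves (c) and proves Proposition \ref{motion}.

\section{Mixing}\label{s:mixing}

We fix a tame path $\beta$ and study the flow of $v^\beta$.

\subsection{Passage through one band}

Consider a band $k$ of generation $l$, and let $y(t)$ be the height of its top lane. The band lies between the heights $y-2h$ and $y$. Put
\[
\mathcal S_k(t)=\{x:\ 3h\le x_2-y(t)\le4h\}.
\]
For $t_0\le7/8$ let $\mathcal Y$ be the flow map from $t_0$ to $t_0+10h$. Let $\mathcal G_k(t_0)$ be the set of $x\in\mathcal S_k(t_0)$ for which there is a number $S$, with $k^6\le|S|\le n^5$, such that
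\begin{equation}\label{good}
|\mathcal Y(x')-x|\le h,\quad|D\mathcal Y(x')-I-SE|\le1/n\qquad\text{for }|x'-x|\le r^2 .
\end{equation}
This is a closed condition on $(x,t_0)$.

\begin{lemma}\label{band}
The area of $\mathcal S_k(t_0)\setminus\mathcal G_k(t_0)$ is $O(hk^{-6})$.
\end{lemma}

\begin{proof}
The other bands are at distance $\gtrsim k^{-2}$. So (F1), (F2) and \eqref{point} give
\begin{equation}\label{zone}
v^\beta=U_l+\sum_{j=1}^Nu^j+O(Nr)\quad\text{in }C^1
\end{equation}
for $|x_2-y|\le10h$, at distance at least $r/10$ from the vortices. We write $\langle b\rangle=1+|b|$.

\emph{Step 1. Offsets.} Fix $x^0\in\mathcal S_k(t_0)$. Put $s=\dot y(t_0)-(U_l)_2(x^0,t_0)=1+O(\e)$, and
\[
L_j=\frac{2\pi s}{V_jr},\qquad L=\frac{8\pi^2sN^3}n=(N^2+j)L_j .
\]
Consider the points $x=x^0+ir\sigma$, $0\le\sigma\le L$. Each vertical section of $\mathcal S_k(t_0)$ can be tiled by such segments up to a remainder of length $N^3r$. It is therefore enough to show that $x\in\mathcal G_k(t_0)$ for all but a fraction $O(k^{-6})$ of these $\sigma$.

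Let $Z(t)$ be the trajectory of $U_l$ with $Z(t_0)=x$. Dipole $j$ passes $Z$ at the times $t_{j,q}$ when $\Re c_j-Z_1=2\pi q$. Define the offsets $b_{j,q}=(Z_2-y_j)(t_{j,q})/r$. By Proposition \ref{motion} and \eqref{treg}, $\frac d{dt}(Z_2-y_j)=-s+O(N^{1/100}h)$. Hence
\[
b_{j,q+1}-b_{j,q}=-L_j\big(1+O(N^{1/100}h)\big),\qquad\p_\sigma b_{j,q}=1+O(h).
\]
Note that $N^{1/100}hL\le1/N$. So there are progressions $\mathcal P_j=p_j+L_j\ZZ$, independent of $\sigma$, such that the offsets of size $O(L)$ are the numbers
\begin{equation}\label{offset}
\sigma-p+O(1/N),\qquad p\in\mathcal P_j .
\end{equation}
We need no information about the $p_j$. Let $\mathcal P$ be the union of the $\mathcal P_j$, with multiplicity. It has period $L$ and density $\sum1/L_j\sim n$. Put
\[
S(\sigma)=\sum_{p\in\mathcal P}g'(\sigma-p).
\]

\emph{Step 2. Choice of $\sigma$.} We require
\begin{equation}\label{G}
\operatorname{dist}(\sigma,\mathcal P)\ge n^{-2},\qquad\sum_{|\sigma-p|\le L}\langle\sigma-p\rangle^{-1}\le n^2,\qquad|S(\sigma)|\ge k^6 .
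\end{equation}
The first condition fails on a fraction $O(1/n)$. The sum in the second has mean $O(n\log L)=O(nk)$, so it fails on a fraction $O(k/n)$.

For the third, let $H_j(\sigma)$ be the number of points of $\mathcal P_j$ within distance $1$ of $\sigma$, and let $H=\sum H_j$. The mean of $H$ is comparable to $n$, and the variances of the $H_j$ add up to $O(n)$. The $a$-th harmonic of $H_j$ has frequency $2\pi a(N^2+j)/L$ and coefficient $O(1/|a|)$. For $i\ne j$ the greatest common divisor of $N^2+i$ and $N^2+j$ is at most $N$. So the $t$-th common frequency has harmonic index at least $tN$ in both functions, and their covariance is $O(N^{-2})$. Thus $H$ has variance $O(n)$, and $H\gtrsim n$ outside a fraction $O(1/n)$.

By Lemma \ref{drift}, $S$ is increasing between consecutive points of $\mathcal P$. In a gap of length $\ell$, at points where $H\gtrsim n$, it satisfies
\[
S'\gtrsim\max(n,\ell^{-2})\ge\sqrt n/\ell .
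\]
Among these points, those with $|S|<k^6$ have measure $O(\ell k^6/\sqrt n)=O(\ell k^{-6})$. Summing over the gaps, we see that \eqref{G} holds outside a fraction $O(k^{-6})$.

Fix such a $\sigma$. The offsets larger than $L/2$ add $O(nk)$ to the sum of reciprocals. So
\begin{equation}\label{sums}
\sum_{j,q}\langle b_{j,q}\rangle^{-1}\les n^2,\qquad\sum_p|g'(\sigma-p)|\les n^4 .
\end{equation}

\emph{Step 3. The trajectory.} Let $Y(t)$ be the trajectory of $v^\beta$ from $x'$, where $|x'-x|\le r^2$, and put $\xi=Y-Z$. Let $R=n^{20}$. A passage is \emph{near} if $|b_{j,q}|\le R$. Its \emph{window} is the time interval $V_j|t-t_{j,q}|\le Rr$. By \eqref{sums} there are $O(n^2R)$ windows, and by (c) they are disjoint. In a window we use the variables $\zeta=(Y-c_j)/r$ and $\tau=V_jt/r$. We claim that
\begin{equation}\label{claim}
\begin{gathered}
|\xi|\le n^3r\quad\text{at all times},\\
\Im\Phi(\zeta)=b_{j,q}+O(n^3/N)\quad\text{at the start of each window}.
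\end{gathered}
\end{equation}
We argue by continuity for the first statement and by induction for the second. Suppose that they hold so far.

In a window, \eqref{zone} shows that $\zeta$ obeys \eqref{pair} up to an error $O(r^{0.9})$ in $C^1$. Compare $\zeta$ with the exact solution of \eqref{pair} that starts at the same point. That solution lies outside the oval, and its level $b$ has $|b|\ge n^{-2}/2$. By \eqref{time} the factor in Gronwall's inequality is at most $n^C$. So throughout the window the two trajectories, and also their linearized propagators, differ by at most $r^{0.8}$.

During the revolution of dipole $j$ centered at $t_{j,q}$, but outside its window, we have $|Y-c_j|\gtrsim V_j|t-t_{j,q}|+r|b_{j,q}|\ge Rr$. Together with \eqref{time} and \eqref{sums} this gives
\[
J:=\sum_j\int\frac{\Gamma_jr}{|Y-c_j|^2}\,dt\les rn^2\log n .
\]
Since $|u^j|\les\Gamma_jr|Y-c_j|^{-2}$ along $Y$, we get $|\xi|\les r^2+hNr+J$. This improves the first statement.

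For the second, let $\psi^j=\Gamma_j(G(\cdot-z_j^+)-G(\cdot-z_j^-))$, $\psi=\sum\psi^j$, and $V=n/(4\pi Nr)$. We have $|\dot c_j-V|\les V/N$ and $|\dot d_j|\les r$. Also $\dot Y=\n^\perp\psi+O(1)$. Therefore
\[
\frac d{dt}\psi(Y,t)=-V\p_1\psi+O\Big(\frac VN\sum_j\frac{\Gamma_jr}{|Y-c_j|^2}\Big).
\]
On the other hand $\dot\xi_2=\p_1\psi+O(|\xi|+Nr)$. Initially $|\psi|/V\le r^{1.9}$. Hence
\[
\xi_2+\psi(Y,t)/V=O(n^3r/N).
\]
At the start of a window of dipole $j$ we have $\zeta_2=b_{j,q}+\xi_2/r+O(R/V)$, and
\[
\frac{\psi}{rV}=2\log\frac{|\zeta-i|}{|\zeta+i|}+O(1/N).
\]
The last three relations give the second statement of \eqref{claim}. In particular $|\mathcal Y(x')-x|\le h$, because $|Z-x|\les\e h$.

\emph{Step 4. The derivative.} A window runs from $\zeta_1=R+O(n^3)$ to $\zeta_1=-R+O(n^3)$. The parts of the exact trajectory beyond these points change the propagator by factors $I+O(R^{-2})$. By Lemma \ref{drift}, \eqref{offset} and \eqref{claim}, the propagator across the window is therefore
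\[
I+g'(\sigma-p)E+O(n^2R^{-2}).
\]
These errors add up to $O(n^4/R)$. Outside the windows,
\[
\int|\n v^\beta(Y,t)|\,dt\les h+\sum_{j,q}\max(|b_{j,q}|,R)^{-2}\les n^2/R .
\]
The matrices $I+g'E$ multiply by adding their slopes. By \eqref{sums} all their partial products have norm $O(n^4)$. The terms of $S(\sigma)$ that have no window add up to $O(n^2/R)$. Thus
\[
D\mathcal Y(x')=I+S(\sigma)E+O(n^8\cdot n^4/R)=I+S(\sigma)E+O(n^{-8}),
\]
which proves \eqref{good}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Call a point with $|x_2|\le3/2$ \emph{free} if its vertical distance from each band $k$ is at least $h_k$. By (F1)--(F3) and \eqref{tilt}, at free points
\begin{equation}\label{free}
|v^\beta|+|\n v^\beta|\les\e,\qquad\p_1v^\beta_2\gtrsim\e\quad\text{if }|x_1|\le1 .
\end{equation}
Moreover, up to a negligible error, $\n v^\beta$ is a function with Lipschitz constant $O(1)$ there.

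\emph{Good labels.} Call a label $a$ bad for band $k$ if $Y_t(a)\in\mathcal S_k(t)\setminus\mathcal G_k(t)$ for a set of times $t\le7/8$ of measure at least $h_k/2$. By Lemma \ref{band} and the preservation of area, these labels have measure $O(k^{-6})$. Call $a\in\mathcal T$ \emph{good} if it is bad for no band, and put $\eta=k_*^{-2}$. The other labels in $\mathcal T$ have measure $O(\eta^2)$.

The bands rise with speed $1+O(\e)$, while free particles move with speed $O(\e)$. So the trajectory of a good label meets the bands in order. It spends a time greater than $h_k/2$ in $\mathcal S_k$, and hence lies in $\mathcal G_k(t_k)$ at some time $t_k$. At $t_k'=t_k+10h_k$ it is at least $2h_k$ below the band, and it is free until $t_{k+1}$. It stays in $|x_1|\le1$, $0\le x_2\le1$, and has left the last band before time $3/4$. Let $S_k$ be the number in \eqref{good}, and put $t'_{k_*-1}=0$.

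We have $t_k-t'_{k-1}\gtrsim k^{-2}$. By \eqref{free}, the backward propagator from $t_k$ to $t'_{k-1}$ is $I+O(\e)$, and its $(2,1)$ entry is $-\gamma_k$ with $\gamma_k\ge k^{-5/2}$.

Let $\xi$ be a tangent vector at time $t_k'$ with $|\xi_1|\le k^3|\xi_2|$. The matrix in \eqref{good} has determinant $1$, so its inverse is $I-S_kE+O(1/n)$. At time $t_k$ the vector is therefore $\xi_2\big(-S_k(1+O(k^{-3})),\,O(1)\big)$. At time $t'_{k-1}$ it is a vector $\tilde\xi$ with
\begin{equation}\label{cone}
\tilde\xi_2=\gamma_kS_k\,\xi_2\,(1+O(k^{-3})),\qquad|\tilde\xi_1|\le(k-1)^3|\tilde\xi_2| .
\end{equation}
Here $|\gamma_kS_k|\ge2$. The same relations, with the same $\gamma_k$ and $S_k$, hold along any trajectory that is within $r_k^2$ of the given one at time $t_k$. Indeed such a trajectory satisfies \eqref{good}, and it is within $2r_k^2$ of the given one throughout $[t'_{k-1},t_k]$.

\emph{Segments.} Fix $t\in[3/4,7/8]$ and a good label $a$. Let $\Lambda_0=1+O(\e)$ be the $(2,2)$ entry of the backward propagator from $t$ to the exit from the last band. Put
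\[
\Lambda=\Lambda_0\prod_{k_*\le k<k_{m+1}}\gamma_kS_k,\qquad\ell=\frac{2\pi}{\kappa|\Lambda|}.
\]
By \eqref{par} and $\nu\ge N_{m+1}^{-A}$, we have $\ell\le\nu^2$. Also $\ell$ has a positive lower bound independent of $a$.

Consider the vertical segment of length $\ell$ that rises from $Y_t(a)$. We claim that for each $k$ its preimage at time $t_k$ lies within $r_k^2$ of $Y_{t_k}(a)$. If this holds for an initial part of the segment, then \eqref{cone} applies to that part. Its preimage at time $t_k$ then has length
\[
\les\frac{k^3}{\kappa\prod_{j<k}|\gamma_jS_j|}\les k^3r_k^3 .
\]
For the last inequality we use the choice of $\kappa$ if $k$ is in the first generation. Otherwise we use \eqref{par}, by which the preceding generation alone gives a factor at least $r_k^{-3}$. The claim follows by continuity.

Let $\mathbf y(\sigma)$, $0\le\sigma\le\ell$, be the preimage of the segment at time $0$. Since $\sum_{k\ge k_*}k^{-3}\les\eta$, \eqref{cone} gives
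\[
\mathbf y_2'=\Lambda(1+O(\eta)),\qquad|\mathbf y_1'|\le k_*^3|\mathbf y_2'| .
\]
So $\kappa\mathbf y_2$ runs through one period at constant speed, up to an error $O(\eta)$, while $\phi(\mathbf y)$ varies by $O(k_*^3/\kappa)=O(\eta)$. Hence $\vartheta=\theta_0\circ Y_t^{-1}$ has average $O(\eta)$ on the segment.

\emph{Conclusion.} Take a compact set of good labels that omits measure $O(\eta^2)$ of $\mathcal T$. On each vertical line we cover its image under $Y_t$ by finitely many nonoverlapping segments of the above kind, always starting from the lowest point not yet covered. On each segment, a smooth function $\varphi$ satisfies
\[
\Big|\int\vartheta\varphi\,dx_2\Big|\les\eta\int|\varphi|\,dx_2+\nu^2\int|\p_2\varphi|\,dx_2 .
\]
Off the segments, $\vartheta$ vanishes except on the image of the omitted labels. Therefore
\[
\Big|\int_{\TT^2}\vartheta\varphi\Big|\les\eta\|\varphi\|_2+\nu^2\|\n\varphi\|_2 .
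\]
This estimate is invariant under translations and holds for every tame $\beta$. By \eqref{rep} it holds with $\theta(t)$ in place of $\vartheta$. Taking $\varphi=\theta(t)$, we obtain
\[
\|\theta(t)\|_2^2\les\eta^2+\nu^2\|\n\theta(t)\|_2,\qquad3/4\le t\le7/8 .
\]
Since $\nu\int\|\n\theta\|_2^2\,dt\les1$ and $\|\theta\|_2$ is nonincreasing, integration in $t$ gives $\|\theta(7/8)\|_2^2\les\eta^2+\nu^{3/2}\les\eta^2$. This proves Proposition \ref{key}. \qed

\section{The inviscid limit}\label{s:limit}

\begin{prop}
Let $u_0$ be as in Theorem \ref{single}, and let $\nu\to0$ outside the set \eqref{except}. Then a subsequence of the solutions converges in $C_w([0,1];L^2)$. Every such limit $u$ is a weak solution of the Euler equations with datum $u_0$, and $\|u(1)\|_2^2\le\delta\|u_0\|_2^2$.
\end{prop}

\begin{proof}
The solutions are bounded in $L^2$ and equicontinuous in time with values in $H^{-3}$. This gives the weak convergence, and the inequality follows by lower semicontinuity.

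For $t\le\nu^{10}$ the planar velocity is within $o(1)$ of $v_0$ in $L^2$. Afterwards it equals $U_{m+1}$ up to a negligible error, by (F1). For fixed $l$, the field $U_l$ is bounded in $H^1$ uniformly in $\nu$ and $t$. By Proposition \ref{motion} the computation behind \eqref{small} is valid at all times, so $\|U_{m+1}-U_l\|_2\les N_l^{-1/3}$. Hence $v$ converges strongly in $C([0,1];L^2)$. We can then pass to the limit in $v\otimes v$ and $v\theta$. The term $\theta^2$ does not enter the equations, since it is independent of $x_3$.
\end{proof}

\end{document}
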